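\documentclass[12pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{observation}{Observation}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\EDP}{\textsc{Planar Edge-Disjoint Paths}}
\newcommand{\NCI}{\textsc{Non-Crossing List Immersion}}
\newcommand{\problem}[3]{\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
#1\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{minipage}}\medskip}

\title{A Single-Exponential Algorithm for Edge-Disjoint Paths in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
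We consider \EDP: given an undirected planar graph and $k$ terminal pairs, decide whether the pairs can be joined by edge-disjoint paths.

For vertex-disjoint paths in planar graphs, Lokshtanov et al.~[STOC 2020] obtained the running time $2^{O(k^2)}\cdot n^{O(1)}$. Their algorithm does not apply to edge-disjoint paths, which may cross. To our knowledge, the best published bound for the edge version on all planar graphs is the doubly exponential one that Cavallaro et al.~[2026] proved for general graphs.

We give a deterministic algorithm with running time $2^{O(k^4)}\cdot n^{O(1)}$. Some solution has only $O(k^2)$ crossings, and the difficulty is to locate them. We show that in a plane graph of carving width $w$, the positions of $h$ crossings can be restricted to $(hw)^{O(h)}$ candidates, regardless of the size of the graph.

\medskip\noindent\emph{Keywords:} Edge-Disjoint Paths, Planar Graphs, Immersion, Carving Width
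\end{abstract}

\section{Introduction}

Joining prescribed pairs of terminals by disjoint paths is a basic problem of algorithmic graph theory. The paths may be required to be vertex-disjoint or only edge-disjoint. When the number $k$ of pairs is part of the input, both versions are NP-complete, even on planar graphs of maximum degree three~\cite{MP93}. Robertson and Seymour~\cite{RS95} solved both in time $f(k)\cdot n^3$, and the dependence on $n$ has since become quadratic~\cite{KKR12} and almost linear~\cite{KPS24}. The dependence on $k$ has been harder to improve. The best published bound, due to Cavallaro et al.~\cite{CGKTW26}, is $2^{2^{k^{O(1)}}}\cdot n^2$. Replacing it by $2^{k^{O(1)}}\cdot n^{O(1)}$ is a central goal in making graph minor theory efficient~\cite{LSZ20}.

For vertex-disjoint paths in planar graphs this goal has been reached. Schrijver~\cite{Sch94} gave an $n^{O(k)}$ algorithm, and Adler et al.~\cite{AKKLST17} showed how to reduce the treewidth to $2^{O(k)}$. Lokshtanov et al.~\cite{LMPSZ20} combined these two approaches into an algorithm with running time $2^{O(k^2)}\cdot n^{O(1)}$. Later work made the dependence on $n$ linear~\cite{COO23}, derived the bound from a kernel~\cite{WZ23}, and extended it to surfaces~\cite{COW26}.

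All these algorithms use the fact that vertex-disjoint paths in a plane graph cannot cross. Edge-disjoint paths can, and the usual translation through the line graph destroys planarity. We study the following problem.

\problem{\EDP}{An undirected planar graph $G$ and pairs $(s_1,t_1),\dots,(s_k,t_k)$ of vertices.}{Are there pairwise edge-disjoint paths $P_1,\dots,P_k$ such that $P_i$ joins $s_i$ to $t_i$?}

Faster algorithms are known under parity or connectivity assumptions, starting with the theorem of Okamura and Seymour~\cite{OS81}. Closest to our result, Kawarabayashi and Kobayashi~\cite{KK15} obtained polynomial time for $k=O((\log n)^{1/2-\varepsilon})$ when the planar graph is Eulerian or $4$-edge-connected. W{\l}odarczyk and Zehavi~\cite{WZ23} showed that the unrestricted problem has no polynomial kernel unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$. For its running time, we know of no published bound better than the one for general graphs. Our main result removes one exponential.

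\begin{restatable}{theorem}{maintheorem}\label{thm:main}
\EDP\ can be solved deterministically in time $2^{O(k^4)}\cdot n^{O(1)}$.
\end{restatable}

In particular, the problem is solvable in polynomial time on all planar graphs for $k=O((\log n)^{1/4})$. A solution can be chosen to have $O(k^2)$ crossings. If their positions were given, treating them as terminals and running the algorithm of~\cite{LMPSZ20} would yield the same bound. We do not prove that the exponent $4$ is optimal.

To find the crossings, we regard them as branch vertices of a pattern graph. Models are defined formally in Definition~\ref{def:model}.

\problem{\NCI}{A plane graph $G$, a graph $H$, and a list $\Lambda(u)\subseteq V(G)$ for each $u\in V(H)$.}{Does $H$ have a model in $G$, that is, an immersion by non-crossing trails that places each $u$ in $\Lambda(u)$?}

\begin{restatable}{theorem}{widththeorem}\label{thm:width}
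Let $G$ be a $2$-connected plane graph of maximum degree at most four and carving width $w$, and let $H$ be a connected graph on $h$ vertices. Then \NCI\ can be solved in time $(hw)^{O(h)}\cdot n^{O(1)}$.
\end{restatable}

We apply Theorem~\ref{thm:width} with $h=O(k^2)$ and $w=2^{O(k^2)}$. Neither obvious approach suffices in this range. Guessing the branch vertices costs $n^{O(h)}$, and ordinary dynamic programming is exponential in $w$.

Our algorithm instead stores a short list of representative placements for each part of the graph. Suppose that the branch vertices in a disc all lie in one connected subgraph. If this subgraph is far from the boundary, we show that only the cyclic pattern of the paths that reach it matters. If it is close, we show that, with few exceptions, the paths outside it constrain it through at most four faces on the boundary. In both cases few placements need to be kept.

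Several ingredients come from earlier work. Encoding paths by words in a free group is Schrijver's idea~\cite{Sch94}. Changing winding numbers in a wide ring appears in~\cite{CMPP13,LMPSZ20,WZ23}. The fact that planarity limits distance patterns underlies~\cite{CEV07,LP19}, and our Lemma~\ref{lem:few} is a statement of this kind for cyclic covers. We also use Baker's shifting technique~\cite{Baker94}, tree--cotree decompositions~\cite{Epp03}, and the three reductions of~\cite{KK15}, which remove large degrees, small edge cuts and clique minors.

\medskip\noindent\textbf{Organization.}
Section~\ref{sec:prelims} collects definitions and known results. Section~\ref{sec:pairs} derives Theorem~\ref{thm:main} from Theorem~\ref{thm:width}, and Section~\ref{sec:width} proves Theorem~\ref{thm:width}. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelims}

Graphs may have parallel edges, and the pattern $H$ may also have loops. We write $n$ for the number of vertices and edges of $G$, and $\delta(X)$ for the set of edges with exactly one end in $X$. Plane graphs are drawn on the sphere. The dual of $G$ is $G^*$, and we call its vertices \emph{nodes}.

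A \emph{trail} is a walk without repeated edges. Two consecutive edges of a trail form a \emph{transition} at their common vertex. Two transitions at the same vertex \emph{cross} if their edges alternate around it. A family of trails is \emph{non-crossing} if the trails are pairwise edge-disjoint and no two of their transitions cross. A small perturbation turns such trails into simple curves with disjoint interiors, so we may speak of the sides of a trail.

\begin{definition}\label{def:model}
A \emph{placement} of $U\subseteq V(H)$ is an injective map $\varphi\colon U\to V(G)$ with $\varphi(u)\in\Lambda(u)$ for all $u\in U$. Its values are the \emph{branch vertices}. A \emph{model} consists of a placement $\varphi$ of $V(H)$ and a non-crossing family containing, for each edge $uv$ of $H$, a nonempty trail from $\varphi(u)$ to $\varphi(v)$. No trail may have a branch vertex as an internal vertex.
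\end{definition}

A \emph{carving} of $G$ rooted at a vertex $v_0$ is a binary tree of vertex sets. Its root is $V(G)\setminus\{v_0\}$, its leaves are singletons, and every other set is the disjoint union of its two children. Its width is the maximum of $|\delta(D)|$ over its sets $D$, and the \emph{carving width} of $G$ is the minimum width of a carving. In graphs of bounded degree, the carving width is at most linear in the treewidth. A carving is a \emph{bond carving} if $G[D]$ and $G-D$ are connected for each of its sets $D$. In a plane graph, the edges dual to $\delta(D)$ then form a cycle $C_D$ of $G^*$.

\begin{proposition}[\cite{ST94}]\label{prop:bond}
A $2$-connected planar graph has a bond carving whose width equals its carving width, and such a carving can be computed in polynomial time.
\end{proposition}

The next four results concern \emph{vertex-disjoint} paths. A non-terminal vertex is \emph{irrelevant} if deleting it does not change the answer.

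\begin{proposition}[\cite{AKKLST17,Maz13}]\label{prop:irrelevant}
There is an integer $c$ such that, in a plane instance with $k$ pairs, a vertex is irrelevant if it lies inside $2^{ck}$ disjoint nested cycles and the closed disc bounded by the outermost one contains no terminal.
\end{proposition}

\begin{proposition}[{\cite[Section 6]{RS95}}]\label{prop:clique}
Given an instance with $k$ pairs and a $K_{10k}$ minor, an irrelevant vertex can be found in polynomial time.
\end{proposition}

\begin{proposition}[\cite{WZ23}, radial diameter reduction]\label{prop:radial}
Given a plane graph of treewidth $t$ and a vertex set $X$, one can delete edges in polynomial time so that every instance with terminals in $X$ keeps its answer, and any two faces are joined by a curve meeting the graph only in $(|X|+t)^{O(1)}$ vertices.
\end{proposition}

\begin{proposition}[\cite{Sch91,Sch94}; see also~\cite{LMPSZ20}]\label{prop:homotopy}
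Given a plane instance and disjoint curves joining its pairs, one can in polynomial time either find a solution, or conclude that no solution is homotopic to these curves in the sphere punctured at the terminals.
\end{proposition}

A non-crossing matching is a word of balanced parentheses, and such a word is determined by the positions where it changes between opening and closing. This gives the following bound.

\begin{observation}\label{obs:count}
The number of non-crossing perfect matchings of $N\ge2$ points on a circle in which at most $q$ pairs are consecutive is $N^{O(q)}$.
\end{observation}

We use these results through the following subroutine. A closely related enumeration appears in~\cite[Section 2.2]{COW26}.

\begin{lemma}\label{lem:solver}
Let $G$ be a plane graph whose treewidth and maximum degree are at most $W$. Suppose that at most $W$ vertices of degree one are matched in pairs, and that they lie on the boundaries of $p$ disjoint closed discs that otherwise avoid $G$. Suppose also that at most $q$ pairs are consecutive on the boundary of a disc. Then we can decide in time $W^{O(p+q)}\cdot n^{O(1)}$ whether a non-crossing family of trails joins the pairs.
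\end{lemma}

\begin{proof}
Replace each vertex of degree $d\ge4$ by a $d\times d$ cylindrical grid, with the $d$ edges attached to its outer cycle. This grid realizes exactly the non-crossing sets of transitions by vertex-disjoint paths. We thus obtain an equivalent vertex-disjoint instance of maximum degree four and treewidth $W^{O(1)}$.

After applying Proposition~\ref{prop:radial}, we can join the $p$ discs by a tree of curves that has $O(p)$ branches and crosses $W^{O(1)}$ edges. Removing the discs and cutting along this tree leaves a single disc.

A solution crosses the tree $W^{O(1)}$ times. Deform it, as a system of curves, until no arc in this disc joins two consecutive crossings of the same branch. Its homotopy class is then determined by the number of crossings on each branch and by a non-crossing matching on the boundary of the disc. Only $O(p+q)$ pairs of this matching are consecutive. By Observation~\ref{obs:count} there are $W^{O(p+q)}$ possibilities. We apply Proposition~\ref{prop:homotopy} to each one that joins the right pairs.
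\end{proof}

\section{Parameterized by the Number of Terminal Pairs}\label{sec:pairs}

This section proves our main result, assuming Theorem~\ref{thm:width}.

\maintheorem*

We first reduce the degree and the width, and then guess how the paths cross. Both steps use a standard uncrossing argument.

\begin{lemma}\label{lem:uncross}
A yes-instance on a plane graph of maximum degree at most four has a solution by edge-disjoint trails whose transitions cross at no more than $\binom k2$ vertices.
\end{lemma}

\begin{proof}
Choose the trails with as few crossings as possible. No trail crosses itself, since we could omit its part between the two visits.

Suppose that two trails cross twice. After possibly reversing one of them, write them as $P_1P_2P_3$ and $Q_1Q_2Q_3$, where $P_2$ and $Q_2$ run from one crossing to the other. Replace them by $P_1Q_2P_3$ and $Q_1P_2Q_3$. Four edges admit only one crossing pairing, so both crossings disappear. No other transition changes, which contradicts our choice.
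\end{proof}

\subsection{Reducing the Width}

\begin{lemma}\label{lem:reduce}
In polynomial time, an instance of \EDP\ can be solved or reduced to a conjunction of instances with at most $k$ pairs, each on a $2$-connected plane graph of maximum degree at most four and carving width $2^{O(k^2)}$.
\end{lemma}

\begin{proof}
Move each terminal to a new pendant vertex. Replace each vertex of degree $d>4$ by a $d\times d$ grid, with its edges attached in order to the top row. Giving each transition its own row shows that the answer is unchanged. The maximum degree is now at most four.

Suppose that a connected set $X$ contains a vertex of degree four and no terminal, and that $|\delta(X)|\le3$. At most one path passes through $X$, so we may contract $X$. Such sets can be found by maximum flow computations. Assume that none is left.

Let $t=10k$ and let $c$ be as in Proposition~\ref{prop:irrelevant}. If the treewidth exceeds $2^{Ck^2}$ for a sufficiently large constant $C$, we find a wall~\cite{RST94,GT12} containing a $t\times t$ array of subwalls, called \emph{cells}, with the following properties.
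\begin{itemize}[nosep]
\item The cells bound disjoint closed discs that contain no terminal.
\item Each cell has $2^{ck^2}+2$ disjoint nested cycles, its \emph{layers}, around a central vertex.
\item The outer layer of each cell has four \emph{gates}, one on each side. Four disjoint paths join the gates to the second layer.
\item Facing gates of neighboring cells are linked by disjoint paths outside the discs.
\end{itemize}
The \emph{core} of a cell is the closed disc bounded by its third layer from the outside.

\emph{Case 1: some core contains no vertex of degree four.} We delete its central vertex. To see that this is safe, take a solution as in Lemma~\ref{lem:uncross}. Split each crossing vertex into four pendant terminals, and replace every other vertex of degree four by a $4$-cycle. The trails become at most $k+2\binom k2=k^2$ vertex-disjoint paths. The core is unchanged and contains no terminal. By Proposition~\ref{prop:irrelevant}, the paths can be rerouted to avoid the central vertex. Undoing the replacements gives a solution that avoids it.

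\emph{Case 2: every core contains a vertex of degree four.} Fix a cell and such a vertex $v$. We claim that the disc of the cell contains edge-disjoint paths from $v$ to its four gates. Otherwise, Menger's theorem gives a connected set $X\ni v$ in the disc such that the gates in $X$ and the edges leaving $X$ within the disc number at most three in total.

If $X$ avoids the outer layer, then $|\delta(X)|\le3$, which we excluded. So $X$ meets the two outer layers. A layer that meets $X$ without being contained in it contributes two leaving edges, so $X$ contains one of these layers. But then each of the four paths from the gates to the second layer contributes a gate or a leaving edge. This contradiction proves the claim.

Let $B_i$ consist of the left and right paths of the cells in row $i$, the top and bottom paths of the cells in column $i$, and the paths linking them. The graphs $B_1,\dots,B_t$ are connected and edge-disjoint, and any two share a vertex. They form a $K_t$ minor in the line graph. We apply Proposition~\ref{prop:clique} to the line graph, with the pendant edges at the terminals as its terminals, and obtain an edge that can be deleted.

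Each step decreases the number of edges, so we eventually reach treewidth $2^{O(k^2)}$. Finally, all $s_i$--$t_i$ paths traverse the same blocks between the same vertices. The instance therefore splits into one instance for each block. Blocks with two vertices are solved directly.
\end{proof}

\subsection{Guessing the Crossing Pattern}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider an instance produced by Lemma~\ref{lem:reduce}. A \emph{pattern} is a connected graph $H$ of maximum degree at most four with at most $k^2+4k$ vertices. Its vertices include the terminals, and the terminal pairs can be joined by edge-disjoint paths in $H$. Each terminal has itself as its list, and every other vertex has the list $V(G)$. All patterns can be listed in time $2^{O(k^2\log k)}$.

We show that the instance has a solution if and only if some pattern has a model.

$(\Leftarrow)$ Replace each edge of the paths in $H$ by its trail. This gives edge-disjoint walks in $G$ joining the terminal pairs.

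$(\Rightarrow)$ Take a solution as in Lemma~\ref{lem:uncross}. Make the terminals and the crossing vertices branch vertices, and split the trails at every visit to a branch vertex. This gives a model of a graph with at most $k$ components.

While there are several components, take a shortest path of $G$ between the images of two different ones. It may have length zero. Make its ends branch vertices, and add it as a trail if it has an edge. Its edges are unused and its interior avoids all trails, so we still have a model. After fewer than $k$ steps we have a model of a pattern.

It remains to apply Theorem~\ref{thm:width} to every pattern. Since $h=O(k^2)$ and $w=2^{O(k^2)}$, the total time is $2^{O(k^4)}\cdot n^{O(1)}$.
\end{proof}

\section{Parameterized by Carving Width}\label{sec:width}

We now turn to the remaining theorem.

\widththeorem*

We may assume that $H$ has maximum degree at most four. The first subsection gives a criterion for exchanging one placement for another inside a disc. The next two use it to shorten lists of placements, and the last one presents the algorithm. In the first three subsections, $U$ is a nonempty proper subset of $V(H)$.

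\subsection{Exchanging Placements in a Disc}

\paragraph{Domains.}
Let $\Delta$ be a face of a connected subgraph of $G^*$. Cutting along this subgraph turns $\Delta$ into a closed disc. An edge of $G$ that crosses the boundary leaves a half-edge, which ends on the boundary circle at a \emph{port}. An edge with both ends in $\Delta$ may leave two half-edges.

We call $\Delta$ a \emph{domain} if the graph $G_\Delta$ drawn in this disc is connected. We also write $\Delta$ for the set of vertices in it. Between any two consecutive ports lies a face of $G_\Delta$, called an \emph{outer site}. Let $\ell$ be an upper bound on the number of ports.

\paragraph{Routings.}
Suppose that a model places exactly the vertices of $U$ in $\Delta$. The boundary cuts its trails into \emph{strands}. Each end of a strand is a port or a \emph{stub}, that is, an end of an edge of $H$ at a vertex of $U$. The \emph{signature} is the matching that the strands define on the stubs and the used ports.

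A \emph{routing} is a placement of $U$ in $\Delta$ together with non-crossing strands in $G_\Delta$ that realize such a signature and do not pass through branch vertices. Replacing the routing of a model by another one with the same signature gives a model.

Since $H$ is connected and $U\ne V(H)$, every branch vertex of a routing is connected to a port through strands and branch vertices. A strand joining two ports is a \emph{chord}. It is \emph{trivial} if one of its sides, called its \emph{inside}, contains no branch vertex. Equivalently, all used ports on that side belong to chords.

\paragraph{Holes.}
A \emph{hole} is a connected subgraph $Q$ of $G_\Delta$, without half-edges, such that the rest of $G_\Delta$ lies in one face of $Q$. We thicken $Q$, together with the faces it encloses, to a closed disc. Its complement in $\Delta$ is an annulus.

Let $A_Q$ be the dual graph of this annulus. Its nodes are the faces of $G_\Delta$ not enclosed by $Q$, and its edges are dual to the edges and half-edges outside $Q$. The nodes incident with a vertex of $Q$ are the \emph{inner sites}.

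Let $\widetilde A_Q$ be the lift of $A_Q$ to the universal cover of the annulus. We write $\dist$ for the distance in $\widetilde A_Q$ and $\tau$ for its translation by one turn. Lifts of outer and inner sites are \emph{outer} and \emph{inner nodes}. The outer nodes are obtained by unrolling the boundary circle, so they do not depend on $Q$.

\begin{definition}\label{def:sketch}
A \emph{sketch} for $(\Delta,U)$ consists of the following.
\begin{itemize}[nosep]
\item A set $X$ of one to four outer sites. They divide the boundary circle into arcs.
\item A sequence of new \emph{terminals} on each arc, at most $\ell$ in total.
\item At most two \emph{breaks}, each with two ends.
\item A perfect matching on the terminals, the stubs and the ends of the breaks. Its pairs of terminals are non-crossing, and no pair is consecutive on the same arc.
\end{itemize}
For each arc, add a new vertex outside the disc. Join it, without crossings, to the ports of the arc and to the terminals of the arc, which become pendant vertices. A placement of $U$ in a hole $Q$ \emph{fits} the sketch if this graph has non-crossing trails that realize the matching and do not pass through branch vertices. Here each break may be created by cutting any edge incident with $Q$ at a point of the hole.
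\end{definition}

Thus a sketch records how many strands cross each arc, but not which ports they use.

\begin{lemma}\label{lem:sketches}
There are $(\ell+h)^{O(|U|)}$ sketches. Whether a placement fits a sketch can be decided in time $(\ell+h+w)^{O(|U|)}\cdot n^{O(1)}$.
\end{lemma}

\begin{proof}
Choose $X$, the numbers of terminals, the number of breaks, and the partners of the at most $4|U|+4$ stubs and break ends. Among the remaining terminals, any consecutive matched pair is separated by a site of $X$ or by a terminal already matched. Observation~\ref{obs:count} now gives the count.

To test a placement, try all choices of edges for the breaks and all assignments of stubs to edges. Removing small discs around the branch vertices and breaks gives an instance of Lemma~\ref{lem:solver} with $p,q=O(|U|)$.
\end{proof}

\paragraph{Height functions.}
Let $L$ be a routing whose branch vertices lie in a hole $Q$. To \emph{prepare} $L$, we declare some trivial chords \emph{shallow}, and we break at most two other trivial chords at points of the hole. We require that:
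\begin{enumerate}[nosep,label=(P\arabic*)]
\item every chord inside a shallow chord is shallow;
\item every trivial chord that is not shallow is broken or has a broken chord inside it.
\end{enumerate}
The two halves of a broken chord count as different strands. All strands other than shallow chords are \emph{essential}. Let $m\ge1$ be the number of ports used by essential strands.

Orient the strands and regard them as generators of a free group. Let $d$ be the distance in its Cayley tree. A walk in $A_Q$ spells a word: at each crossing with a strand, write that generator or its inverse according to the direction of crossing. The word around a vertex outside $Q$ is trivial, because the transitions there do not cross.

Fix an outer node $x_0$ in the first turn whose site is outside all shallow chords. For a node $b$ of $\widetilde A_Q$, let $f(b)$ be the word of any walk from $x_0$ to $b$. Adjacent nodes have values at distance at most one, and $f(\tau b)=g f(b)$, where $g=f(\tau x_0)$.

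The word $g$ lists the essential strands at their $m$ ports, and it is cyclically reduced. Indeed, a cancellation would give an unbroken essential chord with only shallow chords on one side, contrary to (P2). Hence the powers of $g$ lie on a line $(a_t)_{t\in\mathbb Z}$ of the Cayley tree, with $a_0=1$ and $a_{t+m}=ga_t$. We call it the \emph{axis}.

For an outer node $x$, let $\sh(x)$ be the number of shallow chords that have its site inside. Then $f(x)$ is a point $a_{t(x)}$ of the axis followed by $\sh(x)$ shallow letters, and $t(\tau x)=t(x)+m$.

Now choose a set $X$ of one to four outer sites. Delete the shallow chords that have no site of $X$ inside, and turn the remaining used ports into terminals. By (P2), the result is a sketch $S(L,X)$, and the placement of $L$ fits it.

Suppose that another placement $\varphi'$ in $Q$ fits $S(L,X)$, by trails $L'$. Give these trails the generators of the corresponding strands of $L$. They define a function $f'$ on $\widetilde A_Q$ in the same way. We normalize $f'$ to agree with $f$ at one lift of a site of $X$. It then agrees with $f$ at all such lifts, since both systems spell the same word along each arc.

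Let $f^*$ be obtained from $f'$ by erasing the shallow letters. It corresponds to the essential trails of $L'$. It satisfies $f^*(\tau b)=gf^*(b)$ for all $b$, and $f^*(x)=a_{t(x)}$ for all lifts $x$ of sites of $X$.

\begin{lemma}[Exchange]\label{lem:exchange}
Suppose that, for some integer $i$,
\[
d\bigl(f(x),\,g^if^*(z)\bigr)\le\dist(x,z)
\quad\text{for all outer nodes $x$ and inner nodes $z$.}
\]
Then there is a routing with placement $\varphi'$ and the signature of $L$.
\end{lemma}

\begin{proof}
For a node $b$, let $T(b)$ be the set of group elements within distance $\dist(x,b)$ of $f(x)$ for every outer node $x$. This is an intersection of balls containing $f(b)$, so it is a nonempty subtree. Let $f''(b)$ be the point of $T(b)$ nearest to $g^if^*(b)$.

We have $f''(\tau b)=gf''(b)$. Moreover, $f''=f$ on outer nodes, and $f''=g^if^*$ on inner nodes by the hypothesis.

Let $b$ and $b'$ be adjacent. Every point of $T(b)$ is within distance one of $T(b')$, since one step towards $f(b')$ brings it into all the balls defining $T(b')$. The same holds with $b$ and $b'$ interchanged.

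Suppose that the path $y_0\dots y_j$ from $f''(b)$ to $f''(b')$ has length $j\ge2$. By the previous paragraph, $T(b)$ contains $y_1$ and $T(b')$ contains $y_{j-1}$. By the choice of nearest points, the path from $g^if^*(b)$ to $g^if^*(b')$ contains all of $y_0\dots y_j$. This is impossible, as its length is at most one. Hence $d(f''(b),f''(b'))\le1$.

Label each edge outside $Q$ by $f''(b)^{-1}f''(b')$, where $bb'$ is a lift of its dual edge. The label is well defined, and it is trivial, a generator, or the inverse of a generator. At the ports the labels are those of $L$. On the edges incident with $Q$ they are those of the essential trails of $L'$.

Inside the hole, keep these essential trails. At a vertex outside $Q$, the labels multiply to the identity. Cancelling them pairs up the edges with equal generators into non-crossing transitions.

Each generator now has exactly the two ends it had in $L$. Following the transitions from one end therefore leads to the other. Discard closed trails and rejoin the breaks. This gives the required routing.
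\end{proof}

\subsection{Holes Far from the Boundary}

Every set $D$ of a bond carving is a domain bounded by $C_D$, with at most $w$ ports.

\begin{lemma}\label{lem:far}
Let $D\subseteq D^+$ be sets of a bond carving of width $w$ such that $C_D$ and $C_{D^+}$ are at distance at least $6w^2$ in $G^*$. Let $\mathcal F$ be a set of placements of $U$ in $D$. In time $|\mathcal F|\cdot(hw)^{O(|U|)}\cdot n^{O(1)}$ we can select $(hw)^{O(|U|)}$ members of $\mathcal F$ with the following property. For every routing in $D^+$ with placement in $\mathcal F$, there is a routing with the same signature and a selected placement.
\end{lemma}

\begin{proof}
We use the domain $D^+$ and the hole $Q=G[D]$. Let $\delta(D')$ be a minimum cut with $D\subseteq D'\subseteq D^+$, and let $\nu\le w$ be its size. Both sides of this cut are connected, so $D'$ is a domain.

For each sketch for $(D^+,U)$, select one member of $\mathcal F$ that fits it, if there is one. Also consider all matchings on the stubs and the ports of $D'$ that use every port, whose pairs of ports are non-crossing, and in which no two consecutive ports are paired. For each of them, select one member of $\mathcal F$ for which it can be realized in $D'$, if there is one. Observation~\ref{obs:count} and Lemmas~\ref{lem:solver} and~\ref{lem:sketches} give the stated bounds.

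Let $L$ be a routing with placement in $\mathcal F$. Prepare it by declaring all trivial chords shallow. Every essential strand meets $D$, since it ends at a branch vertex or separates two branch vertices. The segments from the $m$ essential ports to $D$ are edge-disjoint, so $m\le\nu$.

\emph{Case 1: $m=\nu$.} Each of these segments crosses $\delta(D')$ exactly once, and together they use all its edges. So $L$ uses every port of $D'$. It has no trivial chord in $D'$, because such a chord would be the middle part of an essential chord that is trivial in $D^+$. Hence its signature in $D'$ is one of the matchings considered, and we can substitute a selected placement there.

\emph{Case 2: $m<\nu$.} Let $X$ consist of the site of $x_0$, and take the selected placement that fits $S(L,X)$. We find an integer $i$ for Lemma~\ref{lem:exchange}.

Fix an inner node $z_0$. The inner sites lie on a cycle of length at most $w$, so $d(f^*(z_0),gf^*(z_0))\le w$. It follows that $f^*(z_0)$ is within distance $w$ of some point $a_s$ of the axis. Put $d_r=\dist(x_0,\tau^rz_0)$.

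Every outer node $x$ is within distance $w$ of some $\tau^px_0$, and every inner node $z$ is within distance $w$ of some $\tau^qz_0$. With $r=q-p$, we obtain
\[
d(f(x),g^if^*(z))\le|s+im+rm|+3w,\qquad \dist(x,z)\ge d_r-2w.
\]
It therefore suffices to find an integer $y\equiv s\pmod m$ with $|y+rm|\le d_r-5w$ for all $r$. These inequalities confine $y$ to an interval of length
\[
\min_{r,r'}\bigl(d_r+d_{r'}-(r-r')m\bigr)-10w.
\]
Shortest walks of lengths $d_r$ and $d_{r'}$ project to a closed walk with winding number $r-r'$. By Menger's theorem, there are $\nu\ge m+1$ edge-disjoint paths from $D$ to the ports. The closed walk crosses each of them at least $|r-r'|$ times. Consequently,
\[
d_r+d_{r'}-|r-r'|\,m\ \ge\ \frac{d_r+d_{r'}}{m+1}\ \ge\ \frac{12w^2}{w}=12w.
\]
The interval has length at least $2w\ge m$, so it contains a suitable $y$.
\end{proof}

\subsection{Holes Close to the Boundary}

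Let $\pi$ assign integers to outer nodes, with $\pi(\tau x)=\pi(x)+\mu$ for a constant $\mu$. For an outer site $\xi$ and a node $b$ of $\widetilde A_Q$, put
\[
c_\xi(b)=\inf\{\pi(x)+\dist(x,b): x\text{ is a lift of }\xi\}.
\]
Then $c_\xi(\tau b)=c_\xi(b)+\mu$.

\begin{definition}\label{def:tripod}
Consider three outer sites and weights $\pi$ on their lifts, with $|\mu|\le\ell$ and with $|\pi|\le2\ell$ in the first turn. One of the sites \emph{wins} at a node $b$ if its value $c_\xi(b)$ is strictly smaller than the other two. The sites and weights form a \emph{tripod} for $Q$ if all these values are finite and each site wins at some inner node. A hole is \emph{narrow} if it has no tripod.
\end{definition}

There are $\ell^{O(1)}$ choices of sites and weights. Each can be tested by shortest-path computations in $A_Q$, adding $\pm\mu$ to the edges that cross a fixed curve from the hole to the boundary.

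If $\xi$ wins at $b$, then it wins at every node of a walk attaining $c_\xi(b)$. In particular, a hole $Q'$ contained in a narrow hole $Q$ is narrow. Indeed, given a tripod for $Q'$, stop its three walks at their first inner nodes of $Q$. As $\widetilde A_Q$ is a subgraph of $\widetilde A_{Q'}$, the three sites still win there.

We show that most holes are narrow, and that few placements are needed in a narrow hole.

\begin{lemma}\label{lem:few}
Let $Q_1,\dots,Q_N$ be disjoint holes in $\Delta$, none of them narrow. Suppose that every inner site of $Q_j$ is joined to an outer site by a path of length at most $\rho$ in $A_{Q_j}$, for all $j$. Then $N\le(\ell+\rho)^{O(1)}$.
\end{lemma}

\begin{proof}
It suffices to bound the number of holes that have the same tripod $(\xi_1,\xi_2,\xi_3,\pi)$.

Let $Q$ be such a hole. For each $i$, choose an inner node $z$ at which $\xi_i$ wins, and a walk $\gamma_i$ that attains $c_{\xi_i}(z)$ with as few edges as possible. The projections of $\gamma_1,\gamma_2,\gamma_3$ to $A_Q$ are disjoint, since different sites win on them. Each projection is a path. Otherwise, $\gamma_i$ would visit a node $b$ and later a node $\tau^jb$, and translating its part up to $b$ would give an optimal walk with fewer edges.

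These paths are short. Let $\sigma$ be a path of length at most $\rho$ from the site of $z$ to an outer site. The walk $\gamma_i$ meets the lifts of $\sigma$ at most $\rho+1$ times. Its first node $x$ is therefore at most $\rho+2$ turns away from a lift $x'$ of $\xi_i$ with $\dist(x',z)\le\rho+\ell$. By optimality, its length is at most
\[
\pi(x')-\pi(x)+\rho+\ell\ \le\ (\rho+3)\ell+\rho=:\lambda.
\]

The three paths of a hole thus cross at most $3\lambda$ other holes. If more than $6\lambda+1$ holes have this tripod, then two of them, $Q$ and $Q'$, are not crossed by each other's paths. Denote their paths by $\gamma_i$ and $\gamma_i'$. We derive a contradiction.

The paths $\gamma_i$ divide the annulus of $Q$ into three sectors, one for each boundary arc between two of the sites. The hole $Q'$ lies in one of them. Likewise, $Q$ lies in one sector of $Q'$. So there is a boundary arc, say from $\xi_1$ to $\xi_2$, whose sector for $Q$ avoids $Q'$ and whose sector for $Q'$ avoids $Q$.

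Lift this arc to the universal cover of $\Delta$ minus both holes, and let $x_1,x_2$ be the ends of the lift. Lift the four paths from these ends. The sector of $Q$ lifts to a disc, whose complement has two components: one beyond $\gamma_1$ and one beyond $\gamma_2$. The sector of $Q'$ also lifts to a disc, so $\gamma_1'$ and $\gamma_2'$ end on the same lift of the boundary of $Q'$. By symmetry, suppose that this lift lies beyond $\gamma_1$.

Then the lift of $\gamma_2'$ meets the lift of $\gamma_1$ at some node. Let $l_1$ and $l_2$ be the lengths of $\gamma_1$ and $\gamma_2'$ up to this node. These two initial segments and the boundary arc form a contractible loop. The segments therefore end at a common node both in $\widetilde A_Q$ and in $\widetilde A_{Q'}$.

In $\widetilde A_Q$ the site $\xi_1$ wins there, so $\pi(x_1)+l_1<\pi(x_2)+l_2$. In $\widetilde A_{Q'}$ the site $\xi_2$ wins there, which gives the opposite strict inequality.
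\end{proof}

\begin{lemma}\label{lem:narrow}
Let $Q$ be a narrow hole in $\Delta$, and let $\mathcal F$ be a set of placements of $U$ in $Q$. For each sketch, select one member of $\mathcal F$ that fits it, if there is one. Then for every routing with placement in $\mathcal F$, there is a routing with the same signature and a selected placement.
\end{lemma}

\begin{proof}
Let $L$ be the given routing. We prepare it, choose $X$, and verify the hypothesis of Lemma~\ref{lem:exchange}.

\emph{Preparing $L$.} For an outer site $\xi$, let $\dep(\xi)$ be the number of trivial chords that have $\xi$ inside. For a trivial chord $P$, let $\dep(P)$ be the number of trivial chords that enclose $P$, counting $P$ itself.

Call $P$ \emph{deep} if some outer site $\xi$ inside $P$ is within distance $\dep(\xi)-\dep(P)$ of an inner site $\zeta$ in $A_Q$. Then $\zeta$ is inside $P$, because leaving $P$ from $\xi$ takes $\dep(\xi)-\dep(P)+1$ steps. A trivial chord enclosing a deep chord is deep.

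Suppose that there are three innermost deep chords $P_1,P_2,P_3$, with witnesses $\xi_i$ and $\zeta_i$. Take $\mu=0$ and $\pi=-\dep$. Then $c_{\xi_i}\le-\dep(P_i)$ at the lifts of $\zeta_i$.

For $j\ne i$, let $s<\dep(P_i)$ be the number of trivial chords enclosing both $P_i$ and $P_j$. A walk from $\xi_j$ to $\zeta_i$ crosses at least $(\dep(\xi_j)-s)+(\dep(P_i)-s)$ chords. At the lifts of $\zeta_i$ we therefore have
\[
c_{\xi_j}\ \ge\ \dep(P_i)-2s\ >\ -\dep(P_i).
\]
This is a tripod, which is impossible. So there are at most two innermost deep chords.

Each of them separates an inner site from the branch vertices, and hence passes through a vertex of $Q$. Break them there, and declare the trivial chords that are not deep to be shallow. Conditions (P1) and (P2) hold. Applying the definition to the outermost shallow chord around an outer site gives
\begin{equation}\label{eq:shallow}
\sh(x)\le\dist(x,z)\quad\text{for all outer nodes $x$ and inner nodes $z$.}
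\end{equation}

\emph{Choosing $X$.} For $\epsilon\in\{+1,-1\}$, consider the weights $\pi_\epsilon(x)=\epsilon\,t(x)-\sh(x)$, with $\mu=\epsilon m$. They satisfy the bounds in Definition~\ref{def:tripod}. The resulting values $c^\epsilon_\xi(b)$ are finite. Indeed, if $a_s$ is the point of the axis nearest to $f(b)$, then $|t(x)-s|\le\dist(x,b)$, so $c^\epsilon_\xi(b)\ge\epsilon s-\ell$.

Let $X_\epsilon$ be an inclusion-minimal set of outer sites that attains $\min_\xi c^\epsilon_\xi(z)$ at every inner node $z$. Each member of $X_\epsilon$ is strictly better than all other members at some inner node. Since $Q$ is narrow, $|X_\epsilon|\le2$. Put $X=X_{+1}\cup X_{-1}$.

\emph{The exchange.} Take the selected placement that fits $S(L,X)$, with trails $L'$ and function $f^*$. We claim that, for every lift $x$ of a site of $X$ and every inner node $z$,
\begin{equation}\label{eq:marked}
\sh(x)+d\bigl(a_{t(x)},f^*(z)\bigr)\le\dist(x,z).
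\end{equation}
A shortest walk from $x$ to $z$ crosses essential trails of $L'$ at least $d(a_{t(x)},f^*(z))$ times. If it crosses none, the claim is~\eqref{eq:shallow}.

Otherwise, note that every essential trail of $L'$ is connected to an essential terminal through trails, branch vertices and breaks. It therefore lies outside all shallow chords of $L'$. So the walk also crosses the $\sh(x)$ shallow chords of $L'$ around the site of $x$, and~\eqref{eq:marked} follows.

Fix $z$. Let $a_s$ be the point of the axis nearest to $f^*(z)$, and let $e$ be its distance from $f^*(z)$. Inequality~\eqref{eq:marked} reads $\sh(x)+|t(x)-s|+e\le\dist(x,z)$. Equivalently,
\[
e+\epsilon s\le\pi_\epsilon(x)+\dist(x,z)\qquad\text{for both values of }\epsilon.
\]
By the choice of $X_\epsilon$, these inequalities extend to all outer nodes $x$. For all of them we obtain
\[
d(f(x),f^*(z))\le\sh(x)+|t(x)-s|+e\le\dist(x,z).
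\]
Lemma~\ref{lem:exchange} applies with $i=0$.
\end{proof}

\subsection{The Dynamic Program}

Fix $u_0\in V(H)$. We try each $v_0\in\Lambda(u_0)$ and set $\Lambda(u_0)=\{v_0\}$. By Proposition~\ref{prop:bond}, we compute a bond carving of width $w$ rooted at $v_0$. From now on, $U\subseteq V(H)\setminus\{u_0\}$ and $W=hw$. The list of placements of the empty set always consists of the empty map.

\begin{definition}
A set $\mathcal F$ of placements of $U$ in $D$ \emph{represents} $(D,U)$ if the following holds. For every model whose placement $\varphi$ satisfies $\varphi^{-1}(D)=U$, there is a model whose placement agrees with $\varphi$ outside $U$ and belongs to $\mathcal F$ on $U$.
\end{definition}

\begin{lemma}\label{lem:step}
Let $D_0$ be a set of the carving with at least two vertices. Suppose that we are given sets of size at most $B$ representing $(D,U)$, for all proper descendants $D$ of $D_0$ and all $U$. In time $B\cdot W^{O(h)}\cdot n^{O(1)}$ we can compute, for every $U$, a set of size $W^{O(|U|)}$ representing $(D_0,U)$. The size bound does not depend on $B$.
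\end{lemma}

\begin{proof}
We first deal with the parts of $D_0$ that are far from its boundary, and then decompose the rest.

\paragraph{Atoms.}
For a descendant $D$ of $D_0$, let $\operatorname{lev}(D)$ be the distance between $C_D$ and $C_{D_0}$ in $G^*$. The cycles of a set and of its child share an edge, because the complement of the other child is connected. So $\operatorname{lev}$ does not decrease from a set to its child, and it increases by at most $w/2$.

Put $R=7w^2$ and consider a threshold $\theta\in\{R,2R,\dots,hR\}$. The \emph{atoms} are the maximal descendants $D$ with $\operatorname{lev}(D)\ge\theta$. For an atom $D$, let $D^+\subseteq D_0$ be its maximal ancestor with $\operatorname{lev}(D^+)\ge\theta-R$. The cycles $C_D$ and $C_{D^+}$ are at distance at least $R-w\ge6w^2$. We apply Lemma~\ref{lem:far} to the given sets for $D$ and obtain a list of $W^{O(|U|)}$ placements for each $U$.

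A vertex of $D_0$ outside the atoms can host at most one vertex of $H$, and its lists contain all placements in it. Call a placement \emph{$\theta$-legal} if its restriction to each atom, and to each such vertex, is listed.

Every model can be made $\theta$-legal for some $\theta$ by moving branch vertices only within atoms. To see this, note that fewer than $h$ sets of the carving have branch vertices in both children. Choose $\theta$ so that no such set within $D_0$ has its level in $[\theta-R,\theta)$. If an atom $D$ contains a branch vertex, then $D^+\setminus D$ contains none. We can therefore use the given representing set for $D$, followed by Lemma~\ref{lem:far}, for one atom after another.

It suffices to handle the $\theta$-legal models for each $\theta$ and take the union of the resulting sets. Fix $\theta$.

\paragraph{Regions.}
Contract each atom, and also $V(G)\setminus D_0$, to a single vertex, and delete the loops. The resulting plane graph $G^\flat$ has maximum degree at most $w$, and its dual is a subgraph of $G^*$.

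Every node of this dual is within distance $\theta+2w$ of $C_{D_0}$ in $G^*$. A passage through an atom can be replaced by a walk along its cycle. Hence the dual of $G^\flat$ has a breadth-first search tree $T^*$ of depth $\rho=W^{O(1)}$. The edges of $G^\flat$ whose duals are not in $T^*$ form a spanning tree $T$.

A \emph{region} is a component of $T$ after deleting one or two edges, provided that it does not contain the vertex obtained from $V(G)\setminus D_0$. There are $O(n^2)$ regions.

Every region is a domain with $\ell=O(\rho)$ ports. Indeed, take the duals of the deleted edges together with the paths of $T^*$ from their ends to the root. This connected subgraph of $G^*$ crosses no other edge of $T$ and no edge inside an atom. It also contains the fundamental cycles that separate the components. So one of its faces contains exactly the vertices of the region.

A subtree of a region $\Delta$ defines a hole in $\Delta$, consisting of its edges and of the graphs $G[D]$ for its atoms $D$. From any inner site, the path of $T^*$ towards the root reaches an outer site within $\rho$ steps without crossing the hole. Thus Lemma~\ref{lem:few} applies to disjoint subtrees.

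\paragraph{Partitioning a region.}
Root a region $\Delta$ arbitrarily. Repeatedly choose a lowest vertex whose subtree, in what remains of $\Delta$, is not narrow. Mark this vertex and remove its subtree. By Lemma~\ref{lem:few}, only $W^{O(1)}$ vertices are marked. Every component of $\Delta$ minus the marked vertices is narrow.

Next mark the vertices of $\Delta$ incident with an edge of $T$ that leaves $\Delta$. Finally, mark the vertices of degree at least three in the minimal subtree containing all marked vertices.

Each component of $\Delta$ minus the marked vertices is now left by at most two edges of $T$, so it is a smaller region. It is still narrow in $\Delta$, because it is contained in a narrow hole. We call these components and the marked vertices the \emph{parts} of $\Delta$. Their number is at most $P=W^{O(1)}$.

\paragraph{Lists.}
By induction on the size of $\Delta$, we compute lists $\mathcal R(\Delta,U)$ of $\theta$-legal placements with the following property. Every $\theta$-legal model with $\varphi^{-1}(\Delta)=U$ can be changed, without moving the other branch vertices, into one whose placement on $U$ is in $\mathcal R(\Delta,U)$.

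A marked vertex is an atom or a vertex of $G$, and so already has its lists. Every other part has its lists by induction. For nonempty $U$, let $\mathcal R(\Delta,U)$ contain:
\begin{enumerate}[nosep,label=(\roman*)]
\item for each distribution of $U$ over at least two parts, all combinations of members of their lists;
\item for each marked vertex, its list for $U$;
\item for each other part $S$, the members of $\mathcal R(S,U)$ selected by Lemma~\ref{lem:narrow} in the domain $\Delta$.
\end{enumerate}

Consider a $\theta$-legal model with $\varphi^{-1}(\Delta)=U$. If it uses at least two parts, apply the induction hypothesis to them one at a time to reach a placement in~(i). If it uses only a marked vertex, its placement is in~(ii). If it uses only a part $S$, first move it into $\mathcal R(S,U)$. All its branch vertices in $\Delta$ then lie in the narrow hole $S$, so Lemma~\ref{lem:narrow} gives a placement in~(iii). This proves the property.

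To bound the size, unfold~(i) repeatedly. A member of $\mathcal R(\Delta,U)$ is described by a laminar family of fewer than $2|U|$ subsets of $U$, and by $O(|U|)$ choices of a part. In addition, each minimal set $U'$ of the family chooses a member of a list as in~(ii) or~(iii). Such a list has size $W^{O(|U'|)}$ by Lemmas~\ref{lem:far} and~\ref{lem:sketches}. The minimal sets partition $U$, so
\[
|\mathcal R(\Delta,U)|\le |U|^{O(|U|)}\cdot P^{O(|U|)}\cdot W^{O(|U|)}=W^{O(|U|)}.
\]

Deleting the vertex obtained from $V(G)\setminus D_0$ splits $T$ into at most $w$ regions. We combine their lists over all distributions of $U$, and take the union over $\theta$. The result represents $(D_0,U)$ and has size $W^{O(|U|)}$.

There are $2^hn^{O(1)}$ lists for each threshold. Each requires at most $B\cdot W^{O(h)}$ tests, and each test takes time $W^{O(h)}\cdot n^{O(1)}$. This gives the claimed running time.
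\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Process the carving from the leaves to the root. For a singleton, keep all placements. For every other set, apply Lemma~\ref{lem:step}. Its size bound does not depend on the input lists, so all lists have size $W^{O(h)}$.

At the root we obtain $W^{O(h)}$ placements of $V(H)\setminus\{u_0\}$. If a model with $\varphi(u_0)=v_0$ exists, then one of these placements extends to a model. We test each of them by trying all $2^{O(h)}$ assignments of the edge ends of $H$ to edges at the branch vertices, and applying Lemma~\ref{lem:solver} with $p,q=O(h)$. The total running time is $(hw)^{O(h)}\cdot n^{O(1)}$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We showed that \EDP\ can be solved in time $2^{O(k^4)}\cdot n^{O(1)}$, without any parity or connectivity assumption. The main step restricts the branch vertices of a non-crossing immersion to a set of placements whose size is polynomial in the carving width for each fixed pattern.

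Several questions remain. The exponent $k^4$ is the product of the number of crossings and the logarithm of the width, each of which we bound by $O(k^2)$. A better width reduction would immediately improve Theorem~\ref{thm:main}, and we do not know whether one exists. It would also be interesting to make the dependence on $n$ linear, as in~\cite{COO23}.

Our proof is specific to the plane. An extension to surfaces would need a version of Lemma~\ref{lem:far} for branch vertices in the middle of a long handle. Whether edge-disjoint paths can be found in time $2^{k^{O(1)}}\cdot n^{O(1)}$ in general graphs remains open.

\end{document}
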